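# Cubic singularities of deformation spaces of closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a cocompact lattice of isometries of hyperbolic 3-space. Near the inclusion, the variety $\mathrm{Hom}(\Gamma,\mathrm O(4,1))$ describes the conformally flat deformations of the hyperbolic structure, and every infinitesimal deformation extends to second order. We show that this variety can nevertheless be singular at the inclusion. Its singularity is then not quadratic. This happens for every subgroup of finite index in the commutator subgroup of a cocompact right-angled reflection group. For an infinite family of lattices we determine the singularity: up to a smooth factor, it is the cubic cone $y(a_1b_1+\dots+a_mb_m)=0$. We deduce that there is a closed manifold, made of sixteen right-angled dodecahedra, whose deformation space is not a topological manifold.

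## Introduction

Let $\Gamma\subset \mathrm O(n,1)$ be a cocompact lattice of isometries of hyperbolic space $\mathbf H^n$, where $n\ge3$. Write $X(\Gamma)$ for the real analytic germ of $\mathrm{Hom}(\Gamma,\mathrm O(n+1,1))$ at the inclusion. When $\Gamma$ is torsion free, its points are the holonomies of the conformally flat structures on $\mathbf H^n/\Gamma$ close to the hyperbolic one. A germ is *quadratic* if it is isomorphic to the germ at the origin of a cone defined by homogeneous quadratic equations.

Kapovich and Millson raised the question whether $X(\Gamma)$ is always quadratic, cf. [9], [10]. For $n=3$ the quadratic obstruction vanishes identically. In this dimension the question is therefore equivalent to one left open by the work of Johnson and Millson [7]: *is $X(\Gamma)$ always smooth?* In this paper we show that it is not.

Let $P\subset\mathbf H^3$ be a compact polyhedron whose dihedral angles all equal $\pi/2$, and let $W$ be the group generated by the reflections in its faces. The commutator subgroup $[W,W]$ is the fundamental group of a closed orientable hyperbolic 3-manifold.

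**Theorem 1.** *For every subgroup $\Gamma$ of finite index in $[W,W]$, the germ $X(\Gamma)$ is singular and is not quadratic. There are three infinitesimal deformations of $\Gamma$, each tangent to a curve of representations, whose general linear combination is tangent to no such curve.*

Here is the geometry behind the proof. A hyperbolic manifold can be bent along an embedded totally geodesic surface. Bending along two surfaces that cross creates, at second order, a cone angle along their intersection. This can be compensated by deforming the hyperbolic structure on the complement of the intersection. The compensating deformation is felt far away. Where a third and a fourth surface cross, it may change the rotation angle of the holonomy along their common geodesic. If it does, bending along the third surface as well is obstructed. Sign characters of $W$ allow us to force such a change and to detect it by linear algebra on $P$.

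For some polyhedra the singularity can be written down. The *Löbell polyhedron* $L_k$, $k\ge5$, is the right-angled polyhedron with two opposite $k$-gons, separated by two rings of $k$ pentagons each. Thus $L_5$ is the dodecahedron. Let $\chi\colon W\to\{\pm1\}$ take the value $1$ on the reflections in one $k$-gon and its $k$ neighbours, and $-1$ on the other generators.

**Theorem 2.** *For $P=L_k$ and $\Gamma=\ker\chi$, the germ $X(\Gamma)$ is analytically isomorphic to the germ at the origin of*
$$\{\,y\,(a_1b_1+\dots+a_{k-3}b_{k-3})=0\,\}\times\mathbf R^{14}\ \subset\ \mathbf R^{2k-5}\times\mathbf R^{14}.$$

Goldman and Millson [5] proved that representation varieties of compact Kähler manifolds are quadratic at a large class of representations. Johnson and Millson [7] used intersecting totally geodesic hypersurfaces to show that $X(\Gamma)$ can be singular for $n\ge4$, by means of a non-zero quadratic obstruction. Kapovich and Millson [10] found non-quadratic singularities for closed hyperbolic 3-manifolds, at the trivial representation and at representations in $\mathrm{SO}(3)$. Obstructed deformations of the hyperbolic holonomy in $\mathrm{SL}(4,\mathbf R)$ appear in the computations of Cooper, Long and Thistlethwaite [4].

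For $X(\Gamma)$ with $n=3$, Kapovich [8] proved smoothness for reflection groups. Tan [13] bent along intersecting surfaces by varying a cone angle, and our second order term is an infinitesimal form of his idea. Further deformations are studied in [2] and [12]. To our knowledge, no singular example was known in this dimension.

The groups in Theorem 2 have torsion, but their singularities affect the topology of the deformation spaces of manifolds.

**Theorem 3.** *For every $k\ge5$ there is a closed orientable hyperbolic 3-manifold $M$, made of sixteen copies of $L_k$, such that no neighbourhood of the hyperbolic holonomy in $\mathrm{Hom}(\pi_1M,\mathrm O(4,1))$ is a topological manifold.*

Sections 1 and 2 contain preliminaries. Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5, respectively.

## 1. Representation varieties

Let $V=\mathbf R^{3,1}$ and $\mathbf R^{4,1}=V\oplus\mathbf Re$, where $e$ is a unit vector orthogonal to $V$. Put $G=\mathrm O(4,1)$. We identify its Lie algebra $\mathfrak g$ with $\Lambda^2\mathbf R^{4,1}$ by the rule $(a\wedge b)x=\langle b,x\rangle a-\langle a,x\rangle b$. As a module over $\mathrm O(3,1)$,
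$$\mathfrak g=\mathfrak h\oplus\mathfrak p,\qquad \mathfrak h=\Lambda^2V,\qquad\mathfrak p=V\wedge e\cong V,$$
and $[\mathfrak p,\mathfrak p]\subset\mathfrak h$. For orthonormal spacelike vectors $n,n'\in V$,
$$[n\wedge e,\;n'\wedge e]=-\,n\wedge n',\qquad[n\wedge e,\;n\wedge n']=n'\wedge e.\tag{1.1}$$

Let $\Gamma$ be a cocompact lattice of isometries of $\mathbf H^3$. For a $\Gamma$-module $N$ and a character $\varepsilon\colon\Gamma\to\{\pm1\}$, write $N_\varepsilon=N\otimes\varepsilon$. Then
$$H^1(\Gamma,\mathfrak h_\varepsilon)=H^2(\Gamma,\mathfrak h_\varepsilon)=0.\tag{1.2}$$
Indeed, restriction to a subgroup of finite index is injective on cohomology with coefficients in a real vector space. We may therefore assume that $\varepsilon$ is trivial and that $\mathbf H^3/\Gamma$ is an orientable manifold. Then $H^1$ vanishes by the Calabi–Weil rigidity theorem [15], and $H^2$ vanishes by Poincaré duality.

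We recall the usual obstruction theory, allowing the group to act on the parameters. Let $R$ be a finite dimensional local real algebra with maximal ideal $\mathfrak m$ and residue field $\mathbf R$, on which $\Gamma$ acts by automorphisms. Then $\Gamma$ acts diagonally on $\mathfrak g\otimes\mathfrak m$. A *deformation over $R$* is a map
$$c\colon\Gamma\to\exp(\mathfrak g\otimes\mathfrak m)\quad\text{with}\quad c(\gamma\gamma')=c(\gamma)\,\gamma\!\cdot\! c(\gamma').$$
When the action on $R$ is trivial, this says that $\gamma\mapsto c(\gamma)\gamma$ is a homomorphism to $G(R)$, that is, an $R$-point of $X(\Gamma)$.

A deformation over $R/\mathfrak m^j$ lifts to $R/\mathfrak m^{j+1}$ if and only if its obstruction class in
$$H^2(\Gamma,\mathfrak g\otimes\mathfrak m^j/\mathfrak m^{j+1})\tag{1.3}$$
vanishes. For $j=2$ this class is a multiple of the cup square of the first order term, formed with the Lie bracket. Obstruction classes commute with restriction to subgroups. Hence *a deformation that does not lift still does not lift after restriction to a subgroup of finite index.*

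The Zariski tangent space of $X(\Gamma)$ is the space of cocycles $Z^1(\Gamma,\mathfrak g)$. By the implicit function theorem, $X(\Gamma)$ embeds in this space as the germ defined by an ideal $I$ of power series without constant or linear terms.

**Proposition 1.4.** *The elements of $I$ have no quadratic terms. Consequently $X(\Gamma)$ is quadratic only if it is smooth.*

*Proof.* By (1.2), every cocycle $z$ is cohomologous to one with values in $\mathfrak p$. Its cup square then lies in $H^2(\Gamma,\mathfrak h)=0$. So $tz$ extends to a point $tz+t^2z'$ over $\mathbf R[t]/(t^3)$. Evaluating $f\in I$ at this point shows that the quadratic part of $f$ vanishes at $z$.

It follows that the local ring of $X(\Gamma)$ agrees with that of a smooth germ modulo the cube of the maximal ideal. A cone defined by quadrics has this property only if all the quadrics are zero. ∎

From now on,
$$R=\mathbf R[s_1,s_2,s_3]/(s_1^2,s_2^2,s_3^2),\qquad\text{so that}\quad \mathfrak m^3=\mathbf R\,s_1s_2s_3 .$$

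**Lemma 1.5.** *Suppose that an $R/\mathfrak m^3$-point of $X(\Gamma)$, with first order term $s_1z_1+s_2z_2+s_3z_3$, does not lift to $R$. Then some $f\in I$ has a cubic part $f_3$ for which the coefficient of $s_1s_2s_3$ in $f_3(s_1z_1+s_2z_2+s_3z_3)$ is non-zero.*

*Proof.* Lift the point arbitrarily to $Z^1(\Gamma,\mathfrak g)\otimes\mathfrak m$. By Proposition 1.4, the value of $f\in I$ at this lift is $f_3(\sum s_iz_i)\in\mathfrak m^3$. By hypothesis, these values are not all zero. ∎

## 2. Right-angled polyhedra and bending

Let $P$ and $W$ be as in the Introduction. For a face $F$, let $n_F\in V$ be its outward unit normal and $r_F$ the corresponding reflection. Write $F\sim F'$ if two faces share an edge. In that case $\langle n_F,n_{F'}\rangle=0$. Normals of distinct faces are never proportional.

The group $W$ has defining relations $r_F^2=1$, and $r_Fr_{F'}=r_{F'}r_F$ for $F\sim F'$. In particular, any choice of signs $\varepsilon(F)=\varepsilon(r_F)$ defines a character. Every finite subgroup of $W$ is conjugate into a vertex stabilizer $(\mathbf Z/2)^3$, so $[W,W]$ is torsion free.

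Let $K$ be the triangulation of the sphere dual to $\partial P$. Its vertices are the faces of $P$. We use the following properties, due to Pogorelov [11] and Andreev [1]:

* three pairwise adjacent vertices of $K$ span a triangle;
* every cycle of length four in $K$ has a chord;
* every vertex has at least five neighbours.

Write $\mathrm{lk}(F)$ for the set of neighbours of $F$, and put $\mathrm{st}(F)=\mathrm{lk}(F)\cup\{F\}$. By the first property, $\mathrm{lk}(F)$ is a cycle without chords.

**Lemma 2.1.** *Let $A$ be a face. The triangles of $K$ with no vertex in $\mathrm{st}(A)$ form a closed disc $D$, which contains every vertex outside $\mathrm{st}(A)$. Each $T\in\mathrm{lk}(A)$ has at least two neighbours in $D$.*

*Proof.* List $\mathrm{lk}(A)$ cyclically as $T_1,\dots,T_k$. Removing $T_{j-1},A,T_{j+1}$ from $\mathrm{lk}(T_j)$ leaves a path $\pi_j$ with at least two vertices, all outside $\mathrm{st}(A)$. Consecutive paths share an end point.

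Suppose that $B$ lies on $\pi_i$ and $\pi_j$, with $i\ne j$. The cycle $A,T_i,B,T_j$ has a chord, so $T_i\sim T_j$. Then $B,T_i,T_j$ span a triangle, and $B$ is the shared end point. Thus the paths form a simple closed curve.

An edge lies on this curve exactly when one of its two triangles has a vertex in $\mathrm{st}(A)$ and the other does not. Hence $D$ is one of the two discs bounded by the curve. A vertex outside $\mathrm{st}(A)$ either lies on the curve or has all its triangles in $D$. ∎

Let $N$ be $V$ or $\mathfrak h$. On $N_\varepsilon$ consider the projections
$$p_F=\tfrac12\big(1-\varepsilon(F)\,r_F\big),$$
where $r_F$ acts in the standard way on $N$. By the presentation of $W$, an assignment $r_F\mapsto2x_F$ extends to a cocycle with values in $N_\varepsilon$ if and only if
$$p_Fx_F=x_F,\qquad p_{F'}x_F=p_Fx_{F'}\quad\text{for }F\sim F'.\tag{2.2}$$
The coboundaries are the families $x_F=p_FY$ with $Y\in N$.

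**Lemma 2.3.** *Let $\sigma,\sigma'$ be triangles of $K$ with common edge $\{B,C\}$, where $\varepsilon(B)=\varepsilon(C)=-1$. Suppose that (2.2) holds on both triangles. Then there are $Y_\sigma,Y_{\sigma'}\in N$ with $x_F=p_FY_\sigma$ for $F\in\sigma$ and $x_F=p_FY_{\sigma'}$ for $F\in\sigma'$. For any such choice, $Y_{\sigma'}-Y_\sigma$ is zero if $N=V$, and is a multiple of $n_B\wedge n_C$ if $N=\mathfrak h$.*

*Proof.* The three reflections belonging to a triangle generate a finite group, so its cocycles are coboundaries. The difference $Y_{\sigma'}-Y_\sigma$ is killed by $p_B$ and $p_C$. It is therefore negated by both $r_B$ and $r_C$, which gives the assertion. ∎

We also need the non-linear form of (2.2). An assignment $c(r_F)=\exp(2X_F)$ extends to a deformation if and only if $r_F\cdot X_F=-X_F$ and
$$\exp(2X_F)\exp(2\,r_F\!\cdot\! X_{F'})=\exp(2X_{F'})\exp(2\,r_{F'}\!\cdot\! X_F)\quad\text{for }F\sim F'.$$
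Here the dot includes the action on the parameters. By the Campbell–Hausdorff formula, the last equation reads
$$\begin{aligned}&(X_F-r_{F'}\!\cdot\! X_F)-(X_{F'}-r_F\!\cdot\! X_{F'})\\&\qquad+[X_F,\,r_F\!\cdot\! X_{F'}]-[X_{F'},\,r_{F'}\!\cdot\! X_F]+\dots=0.\end{aligned}\tag{2.4}$$
The omitted terms are brackets of length at least three in the same four elements.

A *bending datum* is a pair $(h,\varepsilon)$, where $h$ is a real function on the set of faces and $\varepsilon$ is a sign character, such that $\varepsilon=1$ on $\mathrm{st}(F)$ whenever $h_F\ne0$. The element
$$x_F=h_F\,n_F\wedge e\in\mathfrak p_\varepsilon$$
is then negated by $r_F$ and fixed by $r_{F'}$ for every $F'\sim F$. So (2.2) holds, and we obtain a cocycle $\beta(h,\varepsilon)$. Its restriction to $\ker\varepsilon$ is an ordinary infinitesimal deformation.

Let $\delta_F$ be the indicator function of a face $F$. For $h=\delta_F$, this infinitesimal deformation is integrable. Indeed, let $W$ act on a real parameter $t$ through $\varepsilon$. Then
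$$c(r_F)=\exp(2t\,n_F\wedge e),\qquad c(r_{F'})=1\quad(F'\ne F)\tag{2.5}$$
satisfies the relations exactly, and so defines a curve of representations of $\ker\varepsilon$. This is bending in the sense of [7], along the disjoint surfaces lying over $F$.

**Lemma 2.6.** *Given bending data $(h,\varepsilon)$ and $(h',\varepsilon')$, there are $u_F\in\mathfrak h_{\varepsilon\varepsilon'}$ such that*
$$p_Fu_F=u_F,\qquad p_{F'}u_F-p_Fu_{F'}=(h_Fh'_{F'}+h'_Fh_{F'})\;n_F\wedge n_{F'}\quad\text{for }F\sim F'.\tag{2.7}$$

*Proof.* Let $W$ act on $\mathbf R[s,s']/(s^2,s'^2)$, through $\varepsilon$ on $s$ and through $\varepsilon'$ on $s'$. By (1.1) and (2.4), the equations (2.7) say exactly that
$$X_F=(s\,h_F+s'h'_F)\,n_F\wedge e+ss'u_F$$
defines a deformation. The obstruction to finding such $u_F\in\mathfrak g$ is a cup product of two $\mathfrak p$-valued cocycles. It lies in $H^2(W,\mathfrak h_{\varepsilon\varepsilon'})$, which is zero by (1.2). The $\mathfrak h$-component of any solution is again a solution. ∎

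## 3. The third order obstruction

Fix a face $A$, and let $D$ be the disc of Lemma 2.1. Let $\chi=\chi_A$ be the character equal to $1$ on $\mathrm{st}(A)$ and to $-1$ on all other faces. A function $h$ supported on $\mathrm{lk}(A)$ will be called *linear* if there is a vector $v\perp n_A$ in $V$ with $h_T=\langle v,n_T\rangle$ for all $T\in\mathrm{lk}(A)$.

**Theorem 3.1.** *Let $h$ be supported on $\mathrm{lk}(A)$ and not linear. Then there is a bending datum $(\delta_B,\psi)$ with the following property. Let $W$ act on $s_1,s_2,s_3$ through $\chi,1,\psi$, respectively. Then there is a deformation of $W$ over $R/\mathfrak m^3$, with first order term*
$$s_1\,\beta(\delta_A,\chi)+s_2\,\beta(h,1)+s_3\,\beta(\delta_B,\psi),$$
*which does not lift to $R$.*

We first study the second order term produced by the first two summands. It will determine $B$ and $\psi$. Let $u_F\in\mathfrak h_\chi$ solve (2.7) for the data $(\delta_A,\chi)$ and $(h,1)$. Thus
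$$p_Tu_A-p_Au_T=h_T\;n_A\wedge n_T\qquad\text{for }T\in\mathrm{lk}(A),\tag{3.2}$$
and the homogeneous equations (2.2) hold on all other edges. We are free to subtract a coboundary from $u$.

**Lemma 3.3.** *There is no $Y\in\mathfrak h$ such that $u_F=p_FY$ for all vertices $F$ of $D$.*

*Proof.* Suppose there is. After subtracting a coboundary, we have $u_F=0$ on $D$.

Let $T\in\mathrm{lk}(A)$. Since $\chi(T)=1$, we can write $u_T=n_T\wedge v_T$ with $v_T\perp n_T$. If $F\in D$ is adjacent to $T$, then $\chi(F)=-1$, and
$$0=p_Tu_F=p_Fu_T=n_T\wedge\big(v_T-\langle v_T,n_F\rangle n_F\big).$$
So $v_T$ is a multiple of $n_F$. There are at least two such faces $F$, whence $u_T=0$.

Now write $u_A=n_A\wedge v$ with $v\perp n_A$. Then $p_Tu_A=\langle v,n_T\rangle\,n_A\wedge n_T$. By (3.2), $h_T=\langle v,n_T\rangle$ for all $T\in\mathrm{lk}(A)$. Thus $h$ is linear, a contradiction. ∎

**Lemma 3.4.** *There are distinct triangles $\{B,C,U\}$ and $\{B,C,U'\}$ of $D$ such that, after subtracting a coboundary from $u$,*
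$$u_B=u_C=u_U=0,\qquad u_{U'}=\lambda\;n_B\wedge n_C,\qquad\lambda\ne0.$$

*Proof.* For each triangle $\sigma$ of $D$, choose $Y_\sigma$ as in Lemma 2.3. By Lemma 3.3, these elements are not all equal. Since $D$ is a disc, they differ on two triangles $\sigma=\{B,C,U\}$ and $\sigma'=\{B,C,U'\}$ with a common edge. Hence $Y_{\sigma'}-Y_\sigma=\lambda\,n_B\wedge n_C$ with $\lambda\ne0$. Subtract the coboundary of $Y_\sigma$, and note that $p_{U'}$ fixes $n_B\wedge n_C$. ∎

The roles of $B$ and $C$ in this lemma may be interchanged.

*Proof of Theorem 3.1.* Take $B,C,U,U'$ and $u$ as in Lemma 3.4. Define
$$\psi(F)=-1\ \text{ for }F\in\mathrm{lk}(C)\cap\mathrm{st}(A),\qquad\psi(F)=1\ \text{ otherwise}.\tag{3.5}$$
The set $\mathrm{st}(B)\cap\mathrm{lk}(C)=\{B,U,U'\}$ lies in $D$. So $\psi=1$ on $\mathrm{st}(B)$, and $(\delta_B,\psi)$ is a bending datum. By construction,
$$\chi(F)\psi(F)=-1\qquad\text{for every }F\in\mathrm{lk}(C).\tag{3.6}$$

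Let $u'$ solve (2.7) for $(h,1)$ and $(\delta_B,\psi)$. For $(\delta_A,\chi)$ and $(\delta_B,\psi)$ the zero family solves (2.7), because $A$ and $B$ are not adjacent. Therefore
$$X_F=\big(s_1\delta_A(F)+s_2h_F+s_3\delta_B(F)\big)\,n_F\wedge e+s_1s_2\,u_F+s_2s_3\,u'_F$$
defines a deformation over $R/\mathfrak m^3$. Suppose that it lifts to $R$, say as $X_F+s_1s_2s_3\,z_F$ with $z_F\in\mathfrak g$.

Let $\zeta\colon\mathfrak g\to\mathbf R$ be the coefficient of $n_C\wedge e$ in the orthogonal decomposition of $\mathfrak g$ along this element. It is invariant under $\mathrm{Ad}\,r_F$ for every $F\in\mathrm{lk}(C)$. For consecutive faces $F,F'$ of the cycle $\mathrm{lk}(C)$, we apply $\zeta$ to the coefficient of $s_1s_2s_3$ in (2.4). By (3.6), the linear terms contribute
$$2\zeta(z_F)-2\zeta(z_{F'}).$$

Since $A\notin\mathrm{lk}(C)$, neither $X_F$ nor $X_{F'}$ contains the monomial $s_1$. Hence brackets of length three or more contribute nothing. The monomial $s_1s_3$ is also absent. So the only brackets that contribute pair a term in $s_3$ with a term in $s_1s_2$. The monomial $s_3$ occurs only in $X_B$, and the neighbours of $B$ in $\mathrm{lk}(C)$ are $U$ and $U'$. As $u_U=0$, we obtain
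$$\zeta(z_F)=\zeta(z_{F'})$$
on every edge of the cycle other than $\{B,U'\}$. Following the cycle from $B$ through $U$ to $U'$ gives $\zeta(z_B)=\zeta(z_{U'})$.

It remains to consider $(F,F')=(B,U')$. The reflection $r_{U'}$ fixes $s_3\,n_B\wedge e$. The reflection $r_B$ fixes $s_1s_2\,n_B\wedge n_C$, since it negates both $s_1$ and $n_B$. By (1.1), the two brackets in (2.4) contribute
$$2\lambda\,[n_B\wedge e,\;n_B\wedge n_C]=2\lambda\;n_C\wedge e .$$
Thus $2\zeta(z_B)-2\zeta(z_{U'})+2\lambda=0$. It follows that $\lambda=0$, a contradiction. ∎

*Proof of Theorem 1.* Choose $T\in\mathrm{lk}(A)$ and put $h=\delta_T$. There are three consecutive faces $T_1,T_2,T_3$ of $\mathrm{lk}(A)$ different from $T$. The vectors $n_A,n_{T_2}$ are orthonormal, and they are orthogonal to the independent vectors $n_{T_1},n_{T_3}$. These four vectors therefore form a basis of $V$. It follows that $h$ is not linear.

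Apply Theorem 3.1. The group $\Gamma\subset[W,W]$ acts trivially on $R$ and has finite index in $W$. By restriction we obtain an $R/\mathfrak m^3$-point of $X(\Gamma)$ which does not lift to $R$. Hence $X(\Gamma)$ is singular, and by Proposition 1.4 it is not quadratic.

Let $z_1,z_2,z_3$ be the restrictions to $\Gamma$ of the three bending cocycles. Each is tangent to a curve of representations, by (2.5). By Lemma 1.5, some $f\in I$ has a cubic part $f_3$ which does not vanish identically on their span. Since $f_3$ is the lowest order term of $f$, it vanishes on the initial velocity of every curve in $X(\Gamma)$. ∎

## 4. The local model

We use Kuranishi's description of the germ, in the following form; see [5], [6]. Let $\Gamma$ be a normal subgroup of finite index in $W$. Since $H^0(\Gamma,\mathfrak g)=0$, there is an analytic map germ
$$\kappa_\Gamma\colon H^1(\Gamma,\mathfrak g)\to H^2(\Gamma,\mathfrak g),$$
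without constant or linear term, and an isomorphism of analytic germs
$$X(\Gamma)\cong\kappa_\Gamma^{-1}(0)\times\mathbf R^{10}.\tag{4.1}$$
The second factor accounts for conjugation. The derivative of the first projection sends a cocycle to its class.

The map $\kappa_\Gamma$ is constructed by Hodge theory on $\Gamma$-invariant $\mathfrak g$-valued forms on $\mathbf H^3$, and we use $W$-invariant metrics. Then $\kappa_\Gamma$ is $W/\Gamma$-equivariant. Moreover, if $\Gamma'\subset\Gamma$ is another such subgroup, $\kappa_\Gamma$ is the restriction of $\kappa_{\Gamma'}$ to the $\Gamma/\Gamma'$-invariants.

Now let $P=L_k$, with opposite $k$-gons $A$ and $C$. The sets $\mathrm{st}(A)$ and $\mathrm{st}(C)$ partition its $2k+2$ faces. Let $\chi=\chi_A$, $\Gamma=\ker\chi$ and $\kappa=\kappa_\Gamma$. By (1.2),
$$H^q(\Gamma,\mathfrak g)=H^q(W,V)\oplus H^q(W,V_\chi),\qquad q=1,2,$$
and the generator of $W/\Gamma$ acts on the two summands by $1$ and $-1$.

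**Lemma 4.2.** *The space $H^1(W,V)$ consists of the classes of the cocycles $\beta(h,1)$, and has dimension $2k-2$. The space $H^1(W,V_\chi)$ is a line, spanned by the class of $\beta(\delta_A,\chi)$. Furthermore, $H^2(W,V)=0$ and $\dim H^2(W,V_\chi)=1$.*

*Proof.* For the trivial character, the solutions of (2.2) are the families $x_F=h_Fn_F$. The coboundaries are those with $h_F=\langle v,n_F\rangle$ for some $v\in V$. This gives the first assertion.

A cocycle with values in $V_\chi$ is a coboundary on $D$, by Lemma 2.3. We may thus assume that it vanishes there. For $T\in\mathrm{lk}(A)$ we have $x_T\in\mathbf Rn_T$, and a neighbour $F\in D$ gives $x_T=p_Fx_T=p_Tx_F=0$. Only $x_A\in\mathbf Rn_A$ remains. A coboundary which vanishes on two adjacent vertices of $D$ is zero. This gives the second assertion.

By Poincaré duality, $H^2(W,V_\varepsilon)$ is dual to $H^1(W,V_{\varepsilon\cdot\det})$. Lemma 2.3, applied on all of $K$, shows that $H^1(W,V_{\det})=0$. Finally $\chi_A\cdot\det=\chi_C$, so the second assertion, applied to $C$, shows that $H^2(W,V_\chi)$ is a line. ∎

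Thus $\kappa$ is a single function of $2k-1$ variables. Let $y$ be the linear coordinate on $H^1(\Gamma,\mathfrak g)$ which vanishes on $H^1(W,V)$ and equals $1$ on $\beta(\delta_A,\chi)$.

Let $E\subset H^1(\Gamma,\mathfrak g)$ be spanned by the classes of $\beta(\delta_A,\chi)$ and of the $\beta(\delta_F,1)$ with $F\in\mathrm{st}(C)$. These $k+2$ classes are independent, because the normals of the faces in $\mathrm{st}(A)$ span $V$. The quotient $H^1(\Gamma,\mathfrak g)/E$ has dimension $k-3$. It is identified with the space of functions on $\mathrm{lk}(A)$ modulo linear ones.

**Lemma 4.3.** *The zero set of $\kappa$ contains an analytic submanifold $Z$ with tangent space $E$ at the origin.*

*Proof.* We first deform the reflection group, as in [8]. Let $d=2k+2$ be the number of faces, so that there are $3d-6$ edges. Consider the map $V^d\to\mathbf R^{4d-6}$ which sends $(v_F)$ to the numbers $\langle v_F,v_F\rangle$ and $\langle v_F,v_{F'}\rangle$, $F\sim F'$. The kernel of its derivative at $(n_F)$ embeds in $Z^1(W,\mathfrak h)$, which has dimension six by (1.2). Hence the map is a submersion there.

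For small $h$ supported on $\mathrm{st}(C)$, we can therefore find vectors $v_F(h)=n_F+O(|h|^2)$, analytic in $h$, with
$$\langle v_F,v_F\rangle=1-h_F^2,\qquad\langle v_F,v_{F'}\rangle=-h_Fh_{F'}\quad(F\sim F').$$
The vectors $m_F=v_F(h)-h_Fe$ have unit length, and they are orthogonal for adjacent faces. Their reflections define a representation $\rho_h$ of $W$, whose first order term is $\beta(h,1)$.

For $F\in\mathrm{st}(A)$ the vector $m_F$ is orthogonal to $e$. So $m_A\wedge e$ is negated by $\rho_h(r_A)$ and fixed by $\rho_h(r_T)$ for all $T\in\mathrm{lk}(A)$. Hence (2.5) applies to $\rho_h$, with $m_A$ in place of $n_A$ and with the character $\chi$. We obtain an analytic family of representations of $\Gamma$, with parameters $(h,t)$. Its projection to $\kappa^{-1}(0)$ is an immersion at the origin, with tangent image $E$. ∎

*Proof of Theorem 2.* By equivariance, $\kappa$ is odd in $y$. So $\kappa=y\varphi$ for an analytic function $\varphi$. By Proposition 1.4, $\varphi$ vanishes at the origin together with its derivative.

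The function $y$ does not vanish identically on the submanifold $Z$ of Lemma 4.3, so $\varphi$ does. Choose local equations $a_1,\dots,a_{k-3}$ for $Z$ with independent differentials. Then
$$\kappa=y\,(a_1b_1+\dots+a_{k-3}b_{k-3})$$
for analytic functions $b_i$. They vanish at the origin, since $d\varphi$ does. Let $\alpha_i$ and $\beta_i$ be the linear parts of $a_i$ and $b_i$. It suffices to show that $y$, the $\alpha_i$ and the $\beta_i$ are linearly independent.

Let $h$ be supported on $\mathrm{lk}(A)$ and not linear. Here the disc $D$ is the cone on $\mathrm{lk}(C)$ with apex $C$, so all its interior edges contain $C$. In Lemma 3.4 we may therefore take the present $C$ and some $B\in\mathrm{lk}(C)$. By (3.5), $\psi$ is then trivial, and $\Gamma$ acts trivially on $R$.

Write $[h]$ for the class of $\beta(h,1)$. The forms $\alpha_i$ vanish on $E$, and $y$ vanishes on $[h]$ and $[\delta_B]$. Theorem 3.1 and Lemma 1.5 now give
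$$\sum_i\alpha_i([h])\,\beta_i([\delta_B])\ne0\qquad\text{for some }B\in\mathrm{lk}(C).$$
As $h$ varies, $(\alpha_i([h]))_i$ runs through all non-zero vectors of $\mathbf R^{k-3}$. Hence the $\beta_i$ are independent on the span of the classes $[\delta_B]$. On that span, $y$ and the $\alpha_i$ vanish. Finally, $y$ and the $\alpha_i$ are themselves independent, because $y$ is non-zero on $E$.

Thus the $2k-5$ functions $y,a_i,b_i$ form part of a system of $2k-1$ coordinates. The four remaining coordinates and the second factor in (4.1) make up $\mathbf R^{14}$. ∎

## 5. Closed manifolds

We keep the notation of Section 4. Following Vesnin [14], colour the faces of $L_k$ with four colours, adjacent faces receiving different colours. Send the corresponding reflections to the vectors
$$(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,1,1)$$
of $(\mathbf Z/2)^3$. Any three of these are independent, and each has odd coordinate sum. So the kernel $\Lambda$ of the resulting homomorphism is torsion free, preserves orientation and has index eight in $W$.

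The character $\chi$ is trivial on the stabilizer of a vertex of $A$, and this stabilizer maps onto $W/\Lambda$. Hence $\chi$ does not factor through $W/\Lambda$. The normal subgroup
$$\Gamma'=\Lambda\cap\ker\chi$$
therefore has index sixteen. Put $M=\mathbf H^3/\Gamma'$.

We use two facts about cohomology manifolds with coefficients in $\mathbf Z/2$; see [3, Chapters I and V]. The factors of a product which is a cohomology manifold are cohomology manifolds. By Smith's theorem, so is each component of the fixed set of a finite 2-group acting on a cohomology manifold.

*Proof of Theorem 3.* Suppose that $\mathrm{Hom}(\Gamma',G)$ is a topological manifold near the inclusion. By (4.1), a small $W/\Gamma'$-invariant neighbourhood of the origin in $\kappa_{\Gamma'}^{-1}(0)$ is a cohomology manifold. The group $\Gamma/\Gamma'$ has order eight. Its fixed set is a neighbourhood of the origin in $\kappa_\Gamma^{-1}(0)$, whose components must then be cohomology manifolds as well.

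By Section 4, this fixed set has equation $y\sum a_ib_i=0$. Consider a point with $y=0$, $b=0$ and $a\ne0$. Near it, the set is a union of two transverse hypersurfaces. Its top local homology at that point has rank three, whereas for a cohomology manifold the rank is one. Such points accumulate at the origin, a contradiction. ∎

**Remark 5.1.** If $e$ is taken to be timelike, the first bracket in (1.1) changes sign. So do the right-hand sides of (2.7) and (3.2), and the terms quadratic in $h$ in Lemma 4.3. The arguments are otherwise unchanged. All three theorems therefore hold with $\mathrm O(3,2)$ in place of $\mathrm O(4,1)$.

**Remark 5.2.** The reflections are used in an essential way in Lemma 3.3. We do not know whether every closed hyperbolic 3-manifold has a finite cover whose deformation space is singular.
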